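\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,booktabs}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Hm}{\mathcal H}
\newcommand{\wid}{\operatorname{W}^{\infty}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{\MakeUppercase{Spherical Cubes in Every Codimension}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study periodic foams of arbitrary codimension in $\R^n$, and use them to bound width in terms of volume. We show that every compact rectifiable $k$-dimensional set of volume $V>0$ can be mapped into a $(k-1)$-dimensional polyhedron so that no coordinate of any point changes by more than $8V^{1/k}$. The constant depends on neither $k$ nor $n$, and the inequality is optimal apart from its value. This removes the factor $\sqrt k$ from a theorem of Avvakumov and Nabutovsky, who obtained an absolute constant for hypersurfaces. It follows that every closed essential $k$-manifold in $\R^n$ has a noncontractible loop inside an axis-parallel cube of side $16V^{1/k}$. Our main tool is the \emph{foam theorem}, which extends the spherical cubes of Kindler, O'Donnell, Rao, and Wigderson to all codimensions. It also shows that the least volume of a subset of $\R^n/\Z^n$ meeting every homologically nontrivial $k$-cycle is $\binom nk^{1/2}$, up to a constant factor per codimension.
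\end{abstract}

\section{Introduction}\label{sec:intro}

\emph{Widths} measure how far a set is from being lower dimensional. A long thin tube, for instance, is close to a curve, and a surface of small area is close to a graph. Inequalities between width and volume are basic tools in systolic geometry \cite{Gromov1983}, where one would like to know how their constants behave in high dimensions.

We write $\Hm^k$ for the $k$-dimensional Hausdorff measure of the Euclidean metric. A set is \emph{$k$-rectifiable} if it has finite $\Hm^k$ measure and is covered, up to an $\Hm^k$-null set, by countably many Lipschitz images of $\R^k$. The \emph{$\ell^\infty$-width} of a compact set $S\subset\R^n$ is
\begin{equation}\label{eq:width}
\wid_{k-1}(S)=\inf_{\phi}\,\max_{y\in S}\,\norm{\phi(y)-y}_\infty ,
\end{equation}
where $\phi:S\to\R^n$ ranges over the continuous maps whose image lies in a finite polyhedron of dimension at most $k-1$.

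The classical way to bound this quantity is due to Federer and Fleming \cite{FF1960}. One translates a cubical grid until its $(n-k)$-skeleton misses $S$, and then pushes $S$ away from that skeleton. A random translate of the skeleton of the unit grid meets a $k$-rectifiable set $S$ in at most $\binom nk^{1/2}\Hm^k(S)$ points on average. The resulting bound on the width is of order $\sqrt{n/k}\;\Hm^k(S)^{1/k}$, which deteriorates with the ambient dimension.

For $k=1$ there is a much better choice than the grid. The walls of the unit grid have area $n$ per cell. Kindler, O'Donnell, Rao, and Wigderson \cite{KORW2008} found a $\Z^n$-periodic foam whose walls have area $O(\sqrt n)$ per cell, the same order as a sphere enclosing unit volume. They called its cells \emph{spherical cubes}. Avvakumov and Nabutovsky \cite{AN2024} introduced analogues of these foams in higher codimension, and used them in place of the grid. They proved that a closed $k$-manifold $M\subset\R^n$ satisfies
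\begin{equation}\label{eq:AN}
\wid_{k-1}(M)\le C\sqrt k\;\Hm^k(M)^{1/k},
\end{equation}
and that $C\sqrt k$ can be replaced by an absolute constant when $M$ is a hypersurface. Their work left open whether an absolute constant suffices in every codimension. To our knowledge, (\ref{eq:AN}) is the best general bound independent of $n$ obtained so far.

\subsection{Our Contributions}

We show that an absolute constant always suffices. Every compact $k$-rectifiable set $S\subset\R^n$ satisfies
\[
\wid_{k-1}(S)\le 8\,\Hm^k(S)^{1/k}
\]
(Theorem~\ref{thm:width}), and the constant cannot be smaller than $1/2$ for any $k$ and $n$. We deduce a systolic inequality for essential submanifolds, also with an absolute constant (Theorem~\ref{thm:systole}).

We also consider the foam problem itself in codimension $k$, which asks for the least volume of a subset of $\R^n/\Z^n$ that meets every homologically nontrivial $k$-cycle. The cubical skeleton has volume $\binom nk$. We show that the answer lies between $\binom nk^{1/2}$ and $16^k\binom nk^{1/2}$ (Theorem~\ref{thm:spine}). In particular, it is $\binom nk^{1/2+o(1)}$ whenever $k=o(n)$.

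These results follow from the \emph{foam theorem} (Theorem~\ref{thm:foam}). It provides a random periodic foam of codimension $k$ that meets any given $k$-rectifiable set in at most $16^k$ points per unit volume on average, whatever the ambient dimension. Taking the codimension $k$ junctions of a single random foam would cost an extra factor $\sqrt{k!}$ in our estimate. We avoid it by distributing the coordinates at random among $k$ blocks, building an independent foam in each block, and taking the junctions of the product.

\subsection{Work on Related Problems}

The codimension one foam problem was studied by Feige, Kindler, and O'Donnell \cite{FKO2007} in connection with parallel repetition. Its solution in \cite{KORW2008} builds on a construction of Raz \cite{Raz2011}. Alon and Klartag \cite{AK2009} gave another proof using Cheeger's inequality. From \cite{KORW2008} we take the idea of assigning points to random centers by means of a product density that vanishes on the boundary of a cube. We make the assignment by a race between exponential clocks, a device also used in rounding algorithms \cite{BNS2013}. Replacing the Federer--Fleming skeleton by a foam of high codimension, in order to bound $\ell^\infty$-width and to find loops in small cubes, is the approach of Avvakumov and Nabutovsky \cite{AN2024}. Theirs is the closest earlier work to ours.

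There is a parallel theory for the intrinsic metric of a Riemannian $k$-manifold. It begins with Gromov's systolic inequality \cite{Gromov1983}, and includes the bounds on Urysohn width by Guth \cite{Guth2017} and Papasoglu \cite{Papasoglu2020}. Nabutovsky \cite{Nabutovsky2022} obtained constants linear in $k$. Round spheres and projective spaces show that the intrinsic constants must grow at least like $\sqrt k$, so an absolute constant is not possible in that setting.

\section{Definition of Foams}\label{sec:def}

Throughout the paper $1\le k\le n$, and $\T^n=\R^n/\Z^n$. We denote the preimage in $\R^n$ of a set $K\subset\T^n$ by $\widetilde K$. All cubes are axis-parallel. A \emph{unit cube} in $\R^n$ is a set $a+(-\frac12,\frac12)^n$, and a unit cube in $\T^n$ is the image of such a set. The projection is injective on a unit cube, so unit cubes in $\T^n$ are open and contractible.

\begin{definition}\label{def:foam}
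A closed set $K\subset\T^n$ is a \emph{$k$-foam} if $\T^n\setminus K$ is covered by $k$ finite families of open sets, where the sets in each family are pairwise disjoint and each set lies in a unit cube.
\end{definition}

Here $k$ plays the role of the codimension. The next two lemmas record the properties of the cubical skeleton that every foam shares. Both are proved by standard covering arguments.

\begin{lemma}\label{lem:push}
Let $K$ be a $k$-foam, and let $S\subset\R^n$ be a compact set disjoint from $\widetilde K$. Then $S$ is covered by $k$ finite families of pairwise disjoint open sets, each set lying in a unit cube of $\R^n$. Moreover, $\wid_{k-1}(S)\le\frac12$.
\end{lemma}

\begin{proof}
The preimage of an open subset of a unit cube in $\T^n$ is a disjoint union of open subsets of unit cubes in $\R^n$. Hence we may lift the families of Definition~\ref{def:foam}, and keep finitely many sets $U$ that cover $S$.

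Let $a_U$ be the center of a unit cube containing $U$, and let $\{\rho_U\}$ be a subordinate partition of unity on $S$. Put $\phi(y)=\sum_U\rho_U(y)\,a_U$. At most $k$ terms are nonzero at any point, so $\phi(S)$ lies in a finite union of simplices of dimension at most $k-1$. Every center used at $y$ is within $\ell^\infty$-distance $\frac12$ of $y$, and hence so is $\phi(y)$.
\end{proof}

\begin{lemma}\label{lem:cup}
If $K$ is a $k$-foam, then the restriction $H^k(\T^n;\Z_2)\to H^k(\T^n\setminus K;\Z_2)$ is zero. Consequently, $K$ meets every mod $2$ singular $k$-cycle that is homologically nontrivial in $\T^n$.
\end{lemma}

\begin{proof}
Let $U_1,\dots,U_k$ be the unions of the $k$ families. Every class in $H^1(\T^n;\Z_2)$ vanishes on each $U_r$, and so comes from $H^1(\T^n,U_r;\Z_2)$. A product of $k$ such classes therefore comes from $H^k(\T^n,U_1\cup\dots\cup U_k;\Z_2)$, and vanishes on $\T^n\setminus K$. These products span $H^k(\T^n;\Z_2)$. A cycle disjoint from $K$ thus pairs to zero with every cohomology class, and is trivial.
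\end{proof}

\section{Foam Theorem}\label{sec:foam}

We call $K\subset\T^n$ \emph{semialgebraic} if $\widetilde K\cap[0,1]^n$ is a semialgebraic set.

\begin{theorem}[{\bf Foam Theorem}]\label{thm:foam}
For all $1\le k\le n$ there is a random set $K\subset\T^n$ that is almost surely a semialgebraic $k$-foam, and has the following property. For $k\le m\le n$ and every compact $m$-rectifiable set $S\subset\R^n$,
\begin{equation}\label{eq:foam}
\E\,\Hm^{m-k}(S\cap\widetilde K)\ \le\ \frac{16^k}{2}\binom mk^{1/2}\Hm^m(S).
\end{equation}
\end{theorem}

\begin{remark}
The ambient dimension $n$ does not appear in (\ref{eq:foam}), and the distribution of $K$ does not depend on $S$. We use the case $m=k$, where $\Hm^0$ counts points, in Section~\ref{sec:width}. We use the case $m=n$ in Section~\ref{sec:spine}.
\end{remark}

\subsection{Proof of the Foam Theorem}

We first construct a foam from an arbitrary partition of the coordinates into $k$ blocks (Lemma~\ref{lem:isfoam}). We then bound the expected size of each of its strata by an expected Jacobian (Lemma~\ref{lem:stratum}), and compute the second moment of this Jacobian (Lemma~\ref{lem:jacobian}). The last step is to average over the partition.

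\subsubsection{Constructing the foam}

Let $g$ be the continuous function on $\R/\Z$ given by
\[
g(u)=\tfrac{15}{8}\,(1-4u^2)^2\qquad\text{for }\abs u\le\tfrac12 .
\]
It is a probability density, and it vanishes only at $u=\pm\frac12$. If $u$ has density $g$, then the random variable $\sigma=g'(u)/g(u)=-16u/(1-4u^2)$ satisfies
\begin{equation}\label{eq:fisher}
\E\,\sigma=0,\qquad \E\,\sigma^2=\frac{15}{8}\int_{-1/2}^{1/2}256\,u^2\,du=40 .
\end{equation}

Fix a partition of $\{1,\dots,n\}$ into \emph{blocks} $B_1,\dots,B_k$, some of which may be empty. For each $b$, let $\Pi_b$ be a Poisson process on $(\R/\Z)^{B_b}\times(0,\infty)$ with Lebesgue intensity. The $k$ processes are independent. We call their points \emph{sites}. The \emph{score} of a site $(a,t)\in\Pi_b$ at a point $y$ of $\T^n$ or $\R^n$ is
\[
\frac{f_b(y,a)}{t},\qquad\text{where}\quad f_b(y,a)=\prod_{c\in B_b}g(y_c-a_c).
\]
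For an empty block, the torus is a single point of measure one and $f_b=1$. In all cases $\int f_b(y,a)\,da=1$.

Let $W_b(y)$ be the set of sites of $\Pi_b$ with the highest score at $y$. We call these sites the \emph{winners}, and define
\begin{equation}\label{eq:defK}
\omega(y)=\sum_{b=1}^k\bigl(\abs{W_b(y)}-1\bigr),\qquad K=\{y\in\T^n\mid \omega(y)\ge k\}.
\end{equation}

\begin{lemma}\label{lem:isfoam}
Almost surely, all the sets $W_b(y)$ are finite and nonempty, and $K$ is a semialgebraic $k$-foam.
\end{lemma}

\begin{proof}
Almost surely, the positions $a$ of the sites of $\Pi_b$ are dense, and only finitely many sites have $t$ below any given bound. The open sets $\{y\mid f_b(y,a)>0\}$ belonging to the sites then cover $\T^n$. By compactness, there are finitely many sites whose best score is at least some $\delta>0$ at every point. A site with $t>\delta^{-1}\max f_b$ never wins. Thus only finitely many sites matter, and all winning scores are positive.

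The scores are continuous and piecewise polynomial in $y$. Hence $K$ is semialgebraic, and
\begin{equation}\label{eq:usc}
W_b(y')\subset W_b(y)\quad\text{for all $y'$ sufficiently close to $y$.}
\end{equation}
In particular, $\omega$ is upper semicontinuous and $K$ is closed.

For $0\le r\le k-1$, let $X_r=\{y\mid\omega(y)=r\}$. Divide $X_r$ into finitely many nonempty pieces according to the value of $(W_1(y),\dots,W_k(y))$. When $y$ and $y'$ both lie in $X_r$, all the inclusions in (\ref{eq:usc}) must be equalities. So each piece $Y$ is relatively open in $X_r$. Choose one winner for $Y$ in each block, and combine their positions into a point $a\in\T^n$. Since winning scores are positive, $Y$ lies in the unit cube $Q_Y$ centered at $a$. Put
\[
U_Y=\{y\in Q_Y\mid \dist(y,Y)<\dist(y,X_r\setminus Y)\},
\]
where the distance to the empty set is infinite. The set $U_Y$ is open and contains $Y$. The sets $U_Y$ belonging to different pieces of the same $X_r$ are disjoint. As $r$ varies, we obtain $k$ families that cover $\T^n\setminus K$.
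\end{proof}

\subsubsection{The expected size of a stratum}

A \emph{profile} is a vector $j=(j_1,\dots,j_k)$ of nonnegative integers with sum $k$. There are $\binom{2k-1}{k}$ profiles. By (\ref{eq:defK}), the foam is the union of the \emph{strata}
\[
K_j=\{y\mid \abs{W_b(y)}\ge j_b+1\text{ for all }b\}.
\]
Let $\sigma_{c,i}$, for $1\le c\le n$ and $0\le i\le k$, be independent copies of $\sigma$. For a profile $j$, we define random vectors $\eta_{b,i}$ and a random $k$-vector $\xi_j$ by
\begin{equation}\label{eq:xi}
\eta_{b,i}=\sum_{c\in B_b}\sigma_{c,i}\,e_c,\qquad
\xi_j=\bigwedge_{b=1}^k\ \bigwedge_{i=1}^{j_b}\,(\eta_{b,i}-\eta_{b,0}).
\end{equation}
Here $e_1,\dots,e_n$ is the standard basis. We write $e_I$, with $\abs I=k$, for the corresponding orthonormal basis of $\Lambda^k\R^n$. Let $P_y$ denote the orthogonal projection of $\Lambda^k\R^n$ onto $\Lambda^kT_yS$, where $T_yS$ is the approximate tangent space of $S$. It exists at $\Hm^m$-almost every $y\in S$.

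We need two standard formulas. The first is the \emph{Mecke equation} \cite[Theorem~4.4]{LP2018}. For a Poisson process $\Pi$ with diffuse $\sigma$-finite intensity $\mu$ and a measurable function $F\ge0$, it states that
\[
\E\sum_{\substack{z_0,\dots,z_r\in\Pi\\ \text{distinct}}}F(z_0,\dots,z_r;\Pi)
=\int\E\,F\bigl(z_0,\dots,z_r;\Pi\cup\{z_0,\dots,z_r\}\bigr)\,d\mu^{r+1}.
\]
The second is the \emph{coarea formula} for rectifiable sets \cite[3.2.22]{Federer1969}. For an open set $\Omega\subset\R^n$, a smooth map $\Phi:\Omega\to\R^k$, and a Borel function $h\ge0$, it states that
\[
\int_{\R^k}\int_{S\cap\Phi^{-1}(s)}h\,d\Hm^{m-k}\,ds
=\int_{S\cap\Omega}h\,J\Phi\,d\Hm^m,
\]
where $J\Phi(y)=\norm{P_y(\nabla\Phi_1\wedge\dots\wedge\nabla\Phi_k)}$.

\begin{lemma}\label{lem:stratum}
For fixed blocks and every profile $j$,
\[
\E\,\Hm^{m-k}(S\cap\widetilde K_j)\ \le\ \frac{1}{\prod_b(j_b+1)}\int_S\E\,\norm{P_y\xi_j}\,d\Hm^m(y).
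\]
\end{lemma}

\begin{proof}
Consider a list of sites $(a_{b,i},t_{b,i})$, where $1\le b\le k$ and $0\le i\le j_b$. Write $f_{b,i}(y)=f_b(y,a_{b,i})$, and let $\Omega_a\subset\R^n$ be the open set on which all the $f_{b,i}$ are positive. Define a smooth map $\Phi_a:\Omega_a\to\R^k$ and a point $s\in\R^k$ by
\[
(\Phi_a)_{b,i}=\log f_{b,i}-\log f_{b,0},\qquad
s_{b,i}=\log t_{b,i}-\log t_{b,0}\qquad(1\le i\le j_b).
\]
The listed sites have equal positive scores at $y$ within each block exactly when $y\in\Phi_a^{-1}(s)$.

A site $(a',t')$ of block $b$ beats these sites at such a point $y$ exactly when
\[
t'<f_b(y,a')\,\frac{t_{b,0}}{f_{b,0}(y)}.
\]
This region has measure $t_{b,0}/f_{b,0}(y)$. Hence $\Pi_b$ avoids it with probability $\exp(-t_{b,0}/f_{b,0}(y))$.

Every point of $\widetilde K_j$ admits a choice of $j_b+1$ winners in each block $b$, and each such choice can be ordered in $\prod_b(j_b+1)!$ ways. We sum over the ordered lists and apply the Mecke equation in each block. This gives
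\[
\E\,\Hm^{m-k}(S\cap\widetilde K_j)\le\frac1{\prod_b(j_b+1)!}
\iint\int_{S\cap\Phi_a^{-1}(s)}\prod_b e^{-t_{b,0}/f_{b,0}(y)}\,d\Hm^{m-k}(y)\,dt\,da .
\]
The expectation may be moved inside the innermost integral because, for each $a$, almost every slice $S\cap\Phi_a^{-1}(s)$ has $\sigma$-finite $\Hm^{m-k}$ measure.

For $i\ge1$ we substitute $t_{b,i}=t_{b,0}\,e^{s_{b,i}}$, so that $dt_{b,i}=t_{b,0}\,e^{s_{b,i}}\,ds_{b,i}$. On the slice we have $e^{s_{b,i}}=f_{b,i}(y)/f_{b,0}(y)$. The coarea formula now replaces the integrals over $s$ and over the slice by one integral over $S\cap\Omega_a$, with the factor $J\Phi_a$. The remaining integral over $t_{b,0}$ is
\[
\prod_{i=1}^{j_b}\frac{f_{b,i}(y)}{f_{b,0}(y)}\int_0^\infty t^{j_b}e^{-t/f_{b,0}(y)}\,dt
\ =\ j_b!\,\prod_{i=0}^{j_b}f_{b,i}(y).
\]
Exchanging the order of integration, we obtain
\[
\E\,\Hm^{m-k}(S\cap\widetilde K_j)\le\frac1{\prod_b(j_b+1)}
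\int_S\int_{\{a\,\mid\, y\in\Omega_a\}}J\Phi_a(y)\prod_{b,i}f_{b,i}(y)\,da\,d\Hm^m(y).
\]

For fixed $y$, the measure $\prod_{b,i}f_{b,i}(y)\,da$ is a probability measure. Under it, the differences $y_c-(a_{b,i})_c$ are independent with density $g$. Hence the gradients $\nabla\log f_{b,i}(y)$ have the same joint distribution as the vectors $\eta_{b,i}$. The inner integral therefore equals $\E\,\norm{P_y\xi_j}$.
\end{proof}

\subsubsection{Bounding the Jacobian}

We say that a set $I$ of $k$ coordinates \emph{has profile $j$} if $\abs{I\cap B_b}=j_b$ for all $b$.

\begin{lemma}\label{lem:jacobian}
For fixed blocks, every profile $j$, and every linear map $P$ on $\Lambda^k\R^n$,
\[
\E\,\norm{P\xi_j}^2=40^k\prod_b(j_b+1)!\sum_{I\text{ has profile }j}\norm{Pe_I}^2 .
\]
\end{lemma}

\begin{proof}
Write $\xi_j=\sum_ID_I\,e_I$. By (\ref{eq:xi}), $D_I=0$ unless $I$ has profile $j$. If it does, then $D_I$ is, up to sign, the product over $b$ of the determinants
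\[
\det\bigl(\sigma_{c,i}-\sigma_{c,0}\bigr)_{c\in I\cap B_b,\ 1\le i\le j_b}.
\]
This determinant equals the determinant of order $j_b+1$ whose first row is $(1,\dots,1)$ and whose other rows are $(\sigma_{c,0},\dots,\sigma_{c,j_b})$ for $c\in I\cap B_b$. Thus $D_I$ is a signed sum of the monomials
\[
\prod_{c\in I}\sigma_{c,\iota(c)},
\]
where $\iota$ maps each $I\cap B_b$ injectively into $\{0,\dots,j_b\}$. There are $\prod_b(j_b+1)!$ such maps.

Different pairs $(I,\iota)$ give different squarefree monomials in independent variables of mean zero, so these monomials are orthogonal. Each has second moment $40^k$ by (\ref{eq:fisher}). It follows that $\E\,D_ID_{I'}=0$ for $I\ne I'$, and that $\E\,D_I^2=40^k\prod_b(j_b+1)!$ when $I$ has profile $j$. Expanding $\norm{P\xi_j}^2$ gives the result.
\end{proof}

\subsubsection{Averaging over the blocks}

We now assign each coordinate to one of the $k$ blocks, uniformly and independently, before sampling the Poisson processes. This defines the random foam of Theorem~\ref{thm:foam}. A fixed set $I$ has profile $j$ with probability
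\[
\frac{k!}{k^k\prod_bj_b!}.
\]
Since $P_y$ is an orthogonal projection of rank $\binom mk$, we also have $\sum_I\norm{P_ye_I}^2=\binom mk$. Taking the expectation over the blocks as well, Lemma~\ref{lem:jacobian} gives
\begin{equation}\label{eq:average}
\E\,\norm{P_y\xi_j}^2=40^k\,\frac{k!}{k^k}\binom mk\prod_b(j_b+1).
\end{equation}
We combine (\ref{eq:average}) with Lemma~\ref{lem:stratum} and the Cauchy--Schwarz inequality, and discard the remaining factor $\prod_b(j_b+1)^{-1/2}\le1$. Summing over the profiles yields
\[
\E\,\Hm^{m-k}(S\cap\widetilde K)\le c_k\binom mk^{1/2}\Hm^m(S),
\qquad c_k=\binom{2k-1}{k}\Bigl(\frac{40^k\,k!}{k^k}\Bigr)^{1/2}.
\]
Finally, $\binom{2k-1}{k}\le 4^k/(2\sqrt{\pi k})$ and $k!\le e\sqrt k\,(k/e)^k$. Since $e<\pi$ and $40/e<16$, we get
\[
c_k\le\frac12\sqrt{\frac e\pi}\;k^{-1/4}\Bigl(4\sqrt{40/e}\Bigr)^k\le\frac{16^k}{2}.
\]
Together with Lemma~\ref{lem:isfoam}, this proves Theorem~\ref{thm:foam}. \qed

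\begin{remark}\label{rem:oneblock}
Suppose instead that all coordinates are placed in one block. Then Lemmas~\ref{lem:stratum} and~\ref{lem:jacobian} give the constant $(40^kk!/(k+1))^{1/2}$ in place of $c_k$. Its $k$-th root has order $\sqrt k$, as in (\ref{eq:AN}). Using $k$ blocks gains the factor $k^{-k/2}$, at the price of a sum over fewer than $4^k$ profiles.
\end{remark}

\section{Width and Noncontractible Loops}\label{sec:width}

When $S$ has small volume, the foam theorem gives a foam that misses $S$ altogether.

\begin{theorem}\label{thm:width}
Let $S\subset\R^n$ be a compact $k$-rectifiable set, and let $V=\Hm^k(S)$. Then
\[
\wid_{k-1}(S)\le 8\,V^{1/k}.
\]
Moreover, for every $L>0$ with $L\ge16V^{1/k}$, the set $S$ is covered by $k$ finite families of pairwise disjoint open sets, each set lying in a cube of side $L$.
\end{theorem}

\begin{proof}
The set $L^{-1}S$ has volume at most $16^{-k}$. By Theorem~\ref{thm:foam} with $m=k$, the expected number of points in $L^{-1}S\cap\widetilde K$ is at most $\frac12$. Hence this intersection is empty for some $k$-foam $K$. We apply Lemma~\ref{lem:push} and scale back by $L$. This gives the cover, and the bound $\wid_{k-1}(S)\le L/2$ for every admissible $L$.
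\end{proof}

Recall that a closed connected $k$-manifold $M$ is \emph{essential} if the classifying map $M\to B\pi_1(M)$ sends its fundamental class to a nonzero class. Coefficients are in $\Z$ if $M$ is orientable, and in $\Z_2$ otherwise. Aspherical manifolds and real projective spaces are examples.

\begin{theorem}\label{thm:systole}
Let $M\subset\R^n$ be a closed essential $k$-dimensional submanifold, smooth or piecewise linear, of volume $V$. Then some cube of side $16V^{1/k}$ contains a loop in $M$ that is not contractible in $M$.
\end{theorem}

\begin{proof}
Suppose there is no such loop. Take the $k$ families of Theorem~\ref{thm:width} with $L=16V^{1/k}$, and let $U_1,\dots,U_k$ be the intersections of their unions with $M$. A loop in $U_r$ lies in a single member of the family, and so is contractible in $M$. Therefore the universal cover of $M$ is trivial over each $U_r$.

Write $G=\pi_1(M)$. The $k$ trivializations, together with a partition of unity, define a $G$-equivariant map from the universal cover of $M$ to the $k$-fold join $G*\dots*G$. This join is a free $G$-complex of dimension $k-1$. Thus the classifying map factors, up to homotopy, through a complex of dimension $k-1$. It sends the fundamental class to zero, a contradiction.
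\end{proof}

\begin{remark}\label{rem:sharp}
Both theorems are optimal up to the value of the constant. Let $S=[0,1]^k\subset\R^n$, and suppose $\phi$ moves every point by less than $\frac12$ in $\ell^\infty$. By degree theory, the projection of $\phi(S)$ to $\R^k$ contains a neighborhood of the center of $S$. Hence $\wid_{k-1}(S)\ge\frac12$, while $V=1$.

Next, let $M\subset\R^{2k}$ be the product of $k$ round circles of length one. Then $V=1$, and every noncontractible loop projects onto one of the circles. No cube of side less than $1/\pi$ contains such a loop.
\end{remark}

\section{Foams of Least Volume}\label{sec:spine}

Let $A(n,k)$ be the infimum of $\Hm^{n-k}(K)$ over all closed $(n-k)$-rectifiable sets $K\subset\T^n$ that meet every homologically nontrivial mod $2$ $k$-cycle. The result of \cite{KORW2008} gives $A(n,1)=\Theta(\sqrt n)$.

\begin{theorem}\label{thm:spine}
For all $1\le k\le n$,
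\[
\binom nk^{1/2}\le A(n,k)\le 16^k\binom nk^{1/2}.
\]
In particular, $A(n,k)^{1/k}$ is comparable to $\sqrt{n/k}$, with absolute constants.
\end{theorem}

\begin{proof}
We apply Theorem~\ref{thm:foam} with $m=n$ and $S=[0,1]^n$. It gives a semialgebraic $k$-foam with $\Hm^{n-k}(K)\le16^k\binom nk^{1/2}$. A semialgebraic set of finite $\Hm^{n-k}$ measure is $(n-k)$-rectifiable, so the upper bound follows from Lemma~\ref{lem:cup}.

For the lower bound, let $K$ be any competitor, and let $\tau$ be its unit tangent $(n-k)$-vector, defined almost everywhere up to sign. For a set $J$ of $n-k$ coordinates, every fiber of the projection $\T^n\to(\R/\Z)^J$ is a nontrivial $k$-cycle. Thus $K$ projects onto $(\R/\Z)^J$, and the area formula gives $\int_K\abs{\langle\tau,e_J\rangle}\,d\Hm^{n-k}\ge1$. Summing over $J$ and using the Cauchy--Schwarz inequality, we get
\[
\binom nk\le\int_K\sum_J\abs{\langle\tau,e_J\rangle}\,d\Hm^{n-k}\le\binom nk^{1/2}\Hm^{n-k}(K).\qedhere
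\]
\end{proof}

A single foam also carries small representatives of all the mod $2$ homology classes of its own dimension.

\begin{corollary}
Every class in $H_{n-k}(\T^n;\Z_2)$ is represented by a semialgebraic mod $2$ cycle of volume at most $16^k\binom nk^{1/2}$. Some class has no such representative of volume less than $\binom nk^{1/2}$.
\end{corollary}

\begin{proof}
Let $K$ be the foam from the proof above. It can be triangulated, and has dimension at most $n-k$. By Lemma~\ref{lem:cup}, the map $H^k(\T^n,\T^n\setminus K;\Z_2)\to H^k(\T^n;\Z_2)$ is onto. Poincar\'e--Lefschetz duality identifies it with the map $H_{n-k}(K;\Z_2)\to H_{n-k}(\T^n;\Z_2)$. A simplicial mod $2$ cycle in $K$ uses each simplex at most once, so its volume is at most that of $K$.

For the second claim, take the sum of all coordinate subtori of dimension $n-k$. Any representative of this class has odd degree under every projection to $(\R/\Z)^J$ with $\abs J=n-k$. Its support therefore projects onto each of these tori, and the lower bound in the proof of Theorem~\ref{thm:spine} applies.
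\end{proof}

\subsection{Comparison of Bounds}

Table~\ref{tab:compare} lists the bounds on volume given by each construction, together with the constant that multiplies $V^{1/k}$ in the width inequality. The grid gives an absolute constant when $k$ is proportional to $n$, and a single block gives one when $k$ is bounded. At $k\approx\sqrt n$, both constants have order $n^{1/4}$. Random blocks give an absolute constant over the whole range.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{@{}lcc@{}}
\toprule
Construction & Volume in $\T^n$ & Width constant\\
\midrule
Cubical grid \cite{FF1960} & $\binom nk$ & $O(\sqrt{n/k})$\\
One block (Remark~\ref{rem:oneblock}) & $(40^kk!)^{1/2}\binom nk^{1/2}$ & $O(\sqrt k)$, as in \cite{AN2024}\\
$k$ random blocks & $16^k\binom nk^{1/2}$ & $8$\\
\midrule
Lower bound & $\binom nk^{1/2}$ & $1/2$\\
\bottomrule
\end{tabular}
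\caption{Bounds for foams of codimension $k$, and for the $\ell^\infty$-width of $k$-dimensional sets in $\R^n$.}
\label{tab:compare}
\end{table}

\section{Discussion}

The foam theorem lets the Federer--Fleming argument for width run with an absolute constant, provided that volume is Euclidean and displacement is measured coordinate by coordinate. We have not optimized the density $g$ or the number of blocks. What is the best constant in Theorem~\ref{thm:width}? Our results place it between $1/2$ and $8$.

Theorem~\ref{thm:spine} determines $A(n,k)$ up to a factor exponential in $k$. This identifies the leading term of $\log A(n,k)$ when $k=o(n)$, but it does not do so when $k$ is proportional to $n$. In particular, we do not know whether the cubical skeleton can be beaten by an exponential factor in the middle dimension.

Our hypothesis on $S$ is a bound on its total volume. The intrinsic width theorems \cite{Guth2017,Papasoglu2020} need only a bound on the volume of each ball. Is there an absolute constant $c>0$ such that $\wid_{k-1}(S)\le1$ whenever every unit cube meets $S$ in volume at most $c^k$?

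\end{document}
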